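\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}
\newtheorem*{DMM}{Dynamical Manin--Mumford Conjecture (DMM Conjecture)}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
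\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\mult}{mult}

\title{\textbf{On the dynamical Manin--Mumford conjecture for curves in affine spaces: non-exceptional points at infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the dynamical Manin--Mumford conjecture for a curve $C\subseteq\A^N_{\C}$ under a regular endomorphism of degree $d$, in every dimension $N$, provided that some point of $C$ at infinity does not land in a cycle of mean multiplicity at least $d$. In particular, the conjecture holds for all curves in $\A^N$ under every map in a dense Zariski open set of regular endomorphisms. Over $\Qb$ we prove the dynamical Bogomolov conjecture under a weaker hypothesis, which excludes only the higher-dimensional analogues of the point at infinity of a polynomial.
\end{abstract}

\section{Introduction}

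All varieties are irreducible and defined over subfields of $\C$, and we regard $\Qb$ as a subfield of $\C$. A closed subvariety $V$ is \emph{periodic} under an endomorphism $f$ if $f^n(V)=V$ for some $n\geq1$, and \emph{preperiodic} if some $f^m(V)$ is periodic. A point $x$ is \emph{totally invariant} if $f^{-1}(x)=\{x\}$. A \emph{form} is a homogeneous polynomial.

The following conjecture goes back to Zhang \cite{Zha95}.

\begin{DMM}
Let $f$ be a polarized endomorphism of a projective variety. A closed subvariety in which the preperiodic points are Zariski dense is preperiodic.
\end{DMM}

Over $\Qb$, the \emph{dynamical Bogomolov conjecture} asks for the same conclusion when the points of canonical height less than $\varepsilon$ are Zariski dense for every $\varepsilon>0$. Both statements need a correction in general, because of examples coming from complex multiplication \cite{GTZ11}. No correction will be needed here. The two known cases closest to our subject are the following.
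\begin{enumerate}
\item Split endomorphisms of $(\PP^1)^N$. See \cite{GNY18,GNY19,MSW23}, and \cite{JY} for a uniform version.
\item Regular endomorphisms of $\A^2$, for curves having a point at infinity that is not eventually superattracting. This is due to Dujardin, Favre and Ruggiero \cite[Theorem A]{DFR}.
\end{enumerate}
Gauthier and Taflin \cite{GT} obtain uniform results for general pairs consisting of a map and a subvariety, with limited control of the excluded pairs. See also \cite{Xie18} for lifts of Frobenius and \cite{GZ} for H\'enon maps.

We study curves in affine spaces of arbitrary dimension $N\geq2$.

\begin{definition}
A polynomial map $f\colon\A^N\to\A^N$ of degree $d\geq2$ is a \emph{regular endomorphism} if it extends to an endomorphism of $\PP^N$, which we also call $f$. We write $H_\infty=\PP^N\setminus\A^N$ and $f_\infty=f|_{H_\infty}$, and we write $e_{f_\infty}(x)$ for the local degree of $f_\infty$ at $x$. The \emph{mean multiplicity} of a cycle of $f_\infty$ is the geometric mean of $e_{f_\infty}$ over the cycle. The closure in $\PP^N$ of a closed curve $C\subseteq\A^N$ is denoted by $\overline C$.
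\end{definition}

\begin{definition}\label{excdef}
A periodic point $q\in H_\infty$ is \emph{exceptional} if there are an integer $p\geq1$, a closed subvariety $Z\subseteq H_\infty$ of positive dimension with $f^p(Z)=Z$, and a point above $q$ in the normalization of $Z$ which is totally invariant under the lift of $f^p|_Z$.
\end{definition}

For $N=2$ these are the usual exceptional points of the rational function $f_\infty$. For $N=3$ they are the points totally invariant under an iterate of $f_\infty$, together with the points at infinity of periodic rational curves on which an iterate acts as a polynomial. The cycle of an exceptional point has mean multiplicity at least $d$ (Lemma \ref{excmult}).

Our main results are as follows. We write $\hat h$ for the canonical height of $f$.

\begin{theorem}\label{thmA}
Let $f$ be a regular endomorphism of $\A^N$ and let $C\subseteq\A^N$ be a closed curve, both defined over $\Qb$. Suppose that the orbit of some point of $\overline C\cap H_\infty$ contains no exceptional point. If $C$ is not preperiodic, then $\{x\in C(\Qb)\mid\hat h(x)<\varepsilon\}$ is finite for some $\varepsilon>0$.
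\end{theorem}

\begin{theorem}\label{thmB}
Let $f$ be a regular endomorphism of $\A^N_{\C}$ of degree $d$ and let $C\subseteq\A^N_{\C}$ be a closed curve. Suppose that some point of $\overline C\cap H_\infty$ does not land in a cycle of mean multiplicity at least $d$. If $C$ contains infinitely many preperiodic points, then $C$ is preperiodic.
\end{theorem}

\begin{corollary}\label{cor}
For all $N,d\geq2$, there is a dense Zariski open set of regular endomorphisms of $\A^N_{\C}$ of degree $d$ for which the DMM conjecture holds for every curve in $\A^N_{\C}$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The main case is $N\geq3$, where we know no earlier result on all curves outside special families such as those cited above. Superattracting cycles at infinity are allowed, and the open set in Corollary \ref{cor} does not depend on the degree of the curve.
\item We do not settle the conjecture for all regular endomorphisms. Over $\Qb$, the case not covered is that in which every point of $\overline C\cap H_\infty$ lands on an exceptional point.
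\end{enumerate}
\end{remark}

Both theorems rest on the following proposition.

\begin{proposition}\label{mainprop}
Let $f$ and $C$ be defined over $\Qb$, and suppose that $C$ contains a sequence of distinct algebraic points whose canonical heights tend to $0$. Let $q\in\overline C\cap H_\infty$ be a fixed point of $f$. Then $C$ is preperiodic or $q$ is exceptional.
\end{proposition}

The strategy comes from the work of Yang and Zheng \cite{YZ} on the dynamical Mordell--Lang conjecture. They take a limit of the normalized semivaluations given by branches of curves at infinity. They then bound the colengths of its valuation ideals from below by B\'ezout's theorem, and from above by the local degree of $f$. For the forward images of a curve, the branches may become more and more tangent to $H_\infty$. The limit then lives on a subvariety $Z\subseteq H_\infty$, where B\'ezout's theorem says nothing. Our main task is to find an arithmetic substitute for it, which is Proposition \ref{bezout}.

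Section \ref{Sec2} contains the preparations and Section \ref{Sec3} the proofs of the results above. A specialization lemma needed for Theorem \ref{thmB} is proved in the Appendix.

\textbf{Statement on sources.} Besides the argument just described, inequality \eqref{triangle} and the multiplicity condition in Theorem \ref{thmB} are taken from \cite{YZ}. Lemma \ref{harmonic} is from \cite{DFR}. We use the Green matrix of Cantor and Rumely \cite{Rum89}, a slope argument as in \cite{Bos01}, and the construction of inverse branches of Briend--Duval and Dinh--Sibony \cite{BD01,DS10}. The principle that harmonic measure can equal the equilibrium measure only at a totally invariant point is modelled on a one-variable theorem of Lopes \cite{Lop86}.

\section{Preparations}\label{Sec2}

Subsections \ref{sec2.1} and \ref{sec2.2} reduce the problem to a lower bound for certain colengths. They are valid over any countable algebraically closed field $\Bbbk\subseteq\C$ over which $f$ and $C$ are defined. Subsection \ref{sec2.3} draws consequences from the existence of small points, and subsection \ref{sec2.4} proves an estimate in complex dynamics.

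\subsection{Normalized semivaluations and their recurrent limits}\label{sec2.1}

\begin{notation}\label{nota}
We use coordinates $[u,z_1,\dots,z_N]$ with $H_\infty=\{u=0\}$, and we lift $f$ to a homogeneous map $F=(u^d,F_1,\dots,F_N)$. Let $\pi\colon\widetilde C\to\overline C\subseteq\PP^N$ be the normalization. Put $\pi_n=f^n\circ\pi$ and write $\pi^*H_\infty=\sum_{b\in B}m_b[b]$ with $m_b\geq1$. For a form $P$ and $b\in B$, put
$$
\lambda_{n,b}(P)=\frac{\ord_b(\pi_n^*P)}{m_b}\in[0,+\infty].
$$
\end{notation}

We have $\lambda_{n,b}(u)=d^n$. Unless $P$ vanishes on $f^n(C)$, we also have
\begin{equation}\label{bez}
\lambda_{n,b}(P)\leq d^n\deg P\cdot\deg\overline C.
\end{equation}

Let $q\in\overline C\cap H_\infty$ be a fixed point and choose $b_0\in B$ above it. After a linear change of the $z_i$, we may assume $q=[0,\dots,0,1]$. Let $\fm$ be the maximal ideal of $\cO_{\PP^N,q}$, and regard a form $P$ as the element $P/z_N^{\deg P}$ of this ring. Put
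$$
c_n=\min\{\lambda_{n,b_0}(u),\lambda_{n,b_0}(z_1),\dots,\lambda_{n,b_0}(z_{N-1})\}\in(0,d^n],
$$
and let $e=e_{f_\infty}(q)$. We have $f^*\fm\subseteq\fm$. The ideal generated by $u$ and $f^*\fm$ has colength $e$, so it contains $\fm^e$. Hence
\begin{equation}\label{triangle}
c_n\leq c_{n+1}\qquad\text{and}\qquad ec_n\geq\min\{d^n,c_{n+1}\}.
\end{equation}
In particular $c_{n+1}\leq dec_n$. The formula
$$
v_n(h)=\frac{\ord_{b_0}(\pi_n^*h)}{m_{b_0}c_n}
$$
defines a semivaluation $v_n\colon\cO_{\PP^N,q}\to[0,+\infty]$ with $v_n(\fm)=1$.

Suppose that $\cN\subseteq\mathbb N$ is an infinite set along which the limits
$$
w_k(h)=\lim_{n\in\cN}v_{n+k}(h),\qquad\rho_k=\lim_{n\in\cN}\frac{c_{n+k}}{c_n}\in[1,(de)^k]
$$
exist for all $k\geq0$ and all $h$. Then $w_k$ is a semivaluation, and
\begin{equation}\label{evolve}
w_k(\fm)=1,\qquad w_0(h\circ f^k)=\rho_kw_k(h).
\end{equation}
The prime ideal $\{w_k=+\infty\}$ is strictly contained in $\fm$. It defines a closed subvariety $Z_k\subseteq\PP^N$ of positive dimension through $q$, and $w_k$ induces a valuation on $\Bbbk(Z_k)$. The center of this valuation on the normalization of $Z_k$ is a closed point $\hat q_k$ above $q$. By \eqref{evolve}, we have $f^k(Z_0)=Z_k$, and the lift of $f^k$ sends $\hat q_0$ to $\hat q_k$.

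We choose $\cN$ so that these data recur. The auxiliary numbers in the next lemma will be specified in subsection \ref{sec3.1}.

\begin{lemma}\label{recur}
Let $(E_n(j))_{n\geq0,j\geq1}$ be a bounded family of real numbers, nondecreasing in $j$. There are infinite sets $\cN$ and $\cK$ of positive integers with the following properties.
\begin{enumerate}
\item The limits $w_k$, $\rho_k$ and $\mathcal E_k(j)=\lim_{n\in\cN}E_{n+k}(j)$ exist for all $k\geq0$ and $j\geq1$.
\item We have $(Z_k,\hat q_k)=(Z_0,\hat q_0)$ for every $k\in\cK$.
\item As $j\to\infty$, the numbers $\mathcal E_k(j)$ converge uniformly in $k\in\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Bbbk$ is countable, the triples $\xi_n=(v_n,c_{n+1}/c_n,E_n)$ lie in a countable product of compact intervals. Let $\Xi$ be the set of accumulation points, as $n\to\infty$, of the sequences $(\xi_{n+k})_{k\geq0}$ in the product topology. It is a nonempty compact metrizable space, and each of its points comes from a set $\cN$ satisfying (i). The shift maps $\Xi$ continuously to itself, so it has an invariant probability measure.

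On $\Xi$, the pair $(Z_0,\hat q_0)$ is a Borel function with countably many values, and the functions $\mathcal E_0(j)$ converge pointwise as $j\to\infty$. By Egorov's theorem, there is a set of positive measure on which the pair is constant and the convergence is uniform. By Poincar\'e recurrence, some point of this set returns to it infinitely often. We take this point and let $\cK$ be its set of return times.
\end{proof}

From now on we write $(Z,\hat q)=(Z_0,\hat q_0)$ and $r=\dim Z$, and we let $\widehat Z$ be the normalization of $Z$. Let $p\geq1$ be minimal such that $f^p(Z)=Z$ and the lift $\hat g$ of $g=f^p|_Z$ fixes $\hat q$. Every $k\in\cK$ is a multiple of $p$, and $g$ has topological degree $D=d^{pr}$.

\subsection{Colengths and exceptional points}\label{sec2.2}

The \emph{local degree} of a finite surjective morphism of normal varieties at a closed point is the rank of the induced extension of complete local rings. Local degrees are multiplicative under composition, and their sum over a fiber is the degree. So a fixed point is totally invariant if and only if its local degree equals the degree.

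\begin{lemma}\label{excmult}
The cycle of an exceptional point has mean multiplicity at least $d$.
\end{lemma}

\begin{proof}
Use the notation of Definition \ref{excdef}. A general point of the normalization close to the totally invariant point has $d^{p\dim Z}$ preimages, all close to that point. They give distinct points of $H_\infty$ close to $q$ with the same image under $f^p$. Hence $e_{f_\infty^p}(q)\geq d^p$.
\end{proof}

We return to the data given by Lemma \ref{recur}. Put $R=\cO_{\widehat Z,\hat q}$ and
$$
L(t)=\dim_{\Bbbk}R/\{h\in R\mid w_0(h)>t\}.
$$

\begin{lemma}\label{colength}
Suppose that $L(k^2\rho_k)\geq\kappa d^{kr}$ for some $\kappa>0$ and all large $k\in\cK$. Then $C$ is preperiodic or $q$ is exceptional.
\end{lemma}

\begin{proof}
Write $\mult(\mathfrak a)$ for the Hilbert--Samuel multiplicity of an ideal $\mathfrak a\subsetneq R$ of finite colength. The completion of $R$ is equidimensional. By the main theorem of \cite{KMQSY}, there is therefore a constant $\kappa_0$ such that $\dim_{\Bbbk}R/\mathfrak a\leq\kappa_0\mult(\mathfrak a)$ for all such $\mathfrak a$.

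Let $D_0$ be the local degree of $\hat g$ at $\hat q$, and let $k=pl\in\cK$. By \eqref{evolve}, we have $w_0>k^2\rho_k$ on the ideal of $R$ generated by $(f^k)^*\fm^{k^2+1}$. This ideal has multiplicity $D_0^l(k^2+1)^r\mult(\fm R)$. Thus
$$
\kappa D^l\leq L(k^2\rho_k)\leq\kappa_0D_0^l(k^2+1)^r\mult(\fm R)
$$
for large $k\in\cK$. So $D_0=D$, and $\hat q$ is totally invariant under $\hat g$. If $Z\subseteq H_\infty$, then $q$ is exceptional.

Suppose $Z\not\subseteq H_\infty$. Then $w_0(u)<+\infty$, so $d^n/c_n$ is bounded on $\cN$. By \eqref{bez}, every form $P$ with $w_0(P)=+\infty$ vanishes on $f^n(C)$ for large $n\in\cN$. Hence $f^n(C)\subseteq Z$ for some $n$. If $r=1$, then $C$ is preperiodic.

Suppose moreover that $r\geq2$. The inverse image of $H_\infty$ in $\widehat Z$ is a divisor through $\hat q$, and $\hat g$ permutes its components. Let $Y$ be a component through $\hat q$, and let $Y'\subseteq H_\infty$ be its image. An iterate of $f$ lifts to both normalizations $\widehat Y$ and $\widehat Y'$, with the same degree. The fiber of $\widehat Y$ above $\hat q$ is finite and equal to its own inverse image. So after a further iteration, a point $y$ of this fiber is totally invariant. The finite map $\widehat Y\to\widehat Y'$ is equivariant. By multiplicativity, the two lifts have the same local degree at $y$ and at its image. This image is therefore totally invariant, and $q$ is exceptional.
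\end{proof}

\subsection{Schwarz inequalities on a curve with small points}\label{sec2.3}

In this subsection $\Bbbk=\Qb$, and $C$ contains a sequence of distinct points whose canonical heights tend to $0$. Let $K$ be a number field over which $F$, $\pi$ and the points of $B$ are defined. For a place $v$, put $n_v=[K_v:\Q_v]/[K:\Q]$ and $\cG_v(X)=\lim d^{-n}\log|F^n(X)|_v$. For a form $P$ and a point $x\in\PP^N$ with lift $X$, put
$$
\|P\|_v(x)=|P(X)|_v\exp(-\deg P\cdot\cG_v(X)),\qquad h(P)=\sum_vn_v\log\sup_{\PP^N}\|P\|_v.
$$
This is the canonical metric, and $\|P\circ F\|_v=\|P\|_v\circ f$. Let
$$
G_v=-\log\|u\|_v\circ\pi\colon\ \widetilde C_v^{\mathrm{an}}\to[0,+\infty].
$$
At finite places we use Berkovich spaces over $\C_v$ and the potential theory of \cite{Thu05}.

\begin{lemma}[{cf.\ \cite[Section 1]{DFR}}]\label{harmonic}
The points $\pi(b)$ for $b\in B$ are preperiodic. For every $v$, the curvature of the canonical metric on $\pi^*\cO(1)$ vanishes on $\{G_v>0\}$.
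\end{lemma}

\begin{proof}
Let $\nu_v$ be the curvature measure. Computed with the section $u$, the canonical height of $\overline C$ is $\sum_bm_b\hat h(\pi(b))+\sum_vn_v\int G_v\,d\nu_v$; see \cite{CL11}. All terms are nonnegative. By Zhang's inequality \cite[Theorem 1.10]{Zha95}, the sum is at most $2\deg\overline C$ times the essential minimum of $\hat h$ on $\overline C$, which is $0$. So all terms vanish.
\end{proof}

Thus $\log\|P\|_v\circ\pi_n$ is subharmonic on $\{G_v>0\}$ for all $P$ and $n$, and $G_v$ is harmonic there away from $B$.

For $\tau\geq0$, let $g_{v,\tau}(x,y)$ be the Green function of the open set $\{G_v>\tau\}$. It is symmetric, it is positive when $x$ and $y$ are in the same component, and it is zero otherwise. The maximum principle gives
\begin{equation}\label{green}
G_v-\tau=\sum_{b\in B}m_bg_{v,\tau}(\cdot,b)\quad\text{on }\{G_v>\tau\}.
\end{equation}
For almost all $v$, the set $\{G_v>0\}$ is the disjoint union of the residue discs of the points of $B$. So for $b\neq b'$ the sum $\Gamma_{bb'}=\sum_vn_vg_{v,0}(b,b')$ is finite. Join $b$ and $b'$ by an edge if $\Gamma_{bb'}>0$, and let $B_0$ be the connected component of $b_0$ in this graph. It does not change when $K$ is enlarged. Let $\Omega_v(\tau)$ be the union of the components of $\{G_v>\tau\}$ that meet $B_0$. Then $\Omega_v(\tau)\cap B=B_0$. Put
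$$
\lambda_n(P)=\min_{b\in B_0}\lambda_{n,b}(P).
$$

Let $P$ be a form over $K$ with $s=\pi_n^*P\neq0$. For $b\in B$, put
$$
\Phi_v(P,n,b)=\lim_{x\to b}\bigl(\log\|P\|_v(\pi_n(x))+\lambda_{n,b}(P)G_v(x)\bigr).
$$
Then $m_b\Phi_v(P,n,b)$ is the logarithm of the norm of $s^{m_b}(\pi^*u)^{-\ord_bs}$ at $b$. This is a nonzero $K$-rational vector in the fiber at $\pi(b)$ of a power of $\cO(1)$. Since $\hat h(\pi(b))=0$, we get
\begin{equation}\label{product}
\sum_vn_v\Phi_v(P,n,b)=0.
\end{equation}

\begin{lemma}\label{schwarz}
\begin{enumerate}
\item For every form $P$ over $K_v$, we have
$$
\log\|P\|_v\circ\pi_n\leq\log\sup_{\PP^N}\|P\|_v-\lambda_n(P)G_v\quad\text{on }\Omega_v(0)\setminus B_0.
$$
\item For every form $P$ over $\Qb$, we have $\lambda_{n,b}(P)=\lambda_{n,b_0}(P)+O(1)$ for $b\in B_0$, uniformly in $n$.
\item Let $P$ be a form over $K$ with $\pi_n^*P\neq0$. For each $v$, let $\tau_v\geq0$ and let $M_v$ be a harmonic majorant of $\log\|P\|_v\circ\pi_n$ on $\Omega_v(\tau_v)$. Suppose that $\tau_v$ and $M_v$ vanish for almost all $v$. Then
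$$
\sum_vn_v\sum_{b\in B_0}m_b\bigl(M_v(b)+\tau_v\lambda_{n,b}(P)\bigr)\geq0.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\pi_n^*P\neq0$. Write $\lambda_b=\lambda_{n,b}(P)$. For a harmonic majorant $M_v$ on $\Omega_v(\tau)$, the Riesz decomposition gives
$$
\log\|P\|_v\circ\pi_n\leq M_v-\sum_{b\in B_0}m_b\lambda_bg_{v,\tau}(\cdot,b).
$$
Taking $\tau=0$ and $M_v=\log\sup\|P\|_v$, and using \eqref{green}, we get (i). Adding $\lambda_bG_v$ and letting the variable tend to $b\in B_0$, we get
\begin{equation}\label{jensen}
\Phi_v(P,n,b)\leq M_v(b)+\tau\lambda_b+\sum_{b'\in B_0\setminus\{b\}}m_{b'}(\lambda_b-\lambda_{b'})g_{v,\tau}(b,b').
\end{equation}
Multiply by $m_b$ and sum over $B_0$. The last terms cancel by symmetry, and (iii) follows from \eqref{product}.

For (ii), enlarge $K$ so that $P$ is defined over it. Sum \eqref{jensen} over $v$ with $\tau=0$ and $M_v=\log\sup\|P\|_v$. This gives
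$$
\Delta_b:=\sum_{b'\in B_0\setminus\{b\}}m_{b'}\Gamma_{bb'}(\lambda_{b'}-\lambda_b)\leq h(P)\qquad(b\in B_0).
$$
Since $\sum m_b\Delta_b=0$, the numbers $\Delta_b$ are bounded independently of $n$. The linear map $(\lambda_b)\mapsto(\Delta_b)$ is a weighted Laplacian of a connected graph, so its kernel consists of the constants. This proves (ii).
\end{proof}

\subsection{Forms along inverse branches}\label{sec2.4}

Let $v_0$ be the place given by $K\subseteq\C$. We omit the index $v_0$ from $\|\cdot\|$, $\cG$, $G$ and $\Omega$. Let $T$ be the Green current of $f$, whose local potentials are given by $\cG$, and let $\mu=T^r\wedge[Z]/\deg Z$. This is a probability measure on $Z(\C)$. It gives no mass to proper subvarieties, because $\cG$ is continuous. Diameters are taken in the Fubini--Study metric.

\begin{lemma}\label{branches}
For $k$ in an infinite set of multiples of $p$, let $P_k$ be a form of degree $d^k$, and put $\varphi_k=\log(\|P_k\|/\sup_{\PP^N}\|P_k\|)\leq0$. Suppose that $\int\varphi_k\,d\mu\geq-\kappa k$ for a constant $\kappa$. Then there are $\eta,\theta,\kappa'>0$ and, for infinitely many $k$, an open set $O_k\subseteq Z(\C)$ such that
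\begin{enumerate}
\item $\mu(O_k)\geq\theta$, and
\item $\varphi_k\geq-\kappa'k$ on every connected set $\Sigma\subseteq Z(\C)$ which meets $O_k$ and satisfies $\diam f^k(\Sigma)\leq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a hypersurface section $Y$ of $Z$ such that $g$ is an \'etale covering of smooth varieties over $Z\setminus Y$. Pushing forward by $g$ multiplies the degree of an $(r-1)$-cycle by $Dd^{-p}$. So the positive closed current
$$
S'=\sum_{j\geq0}(j+1)^{4r}D^{-j}g^j_*[Y]
$$
has finite mass. For $k=pl$, the current $S_k=D^{-l}g^l_*[\mathrm{div}(P_k|_Z)]$ has mass $\deg Z$. Passing to a subsequence, we may assume $S_k\to S$. By \cite{Siu74}, the points where $S+S'$ has positive Lelong number lie in countably many proper subvarieties of $Z$. So there is a smooth point of $Z$ in the support of $\mu$ at which this Lelong number is zero. Let $U_a$ be the ball of radius $a$ in a chart of $Z$ centered at this point. The mass of $S+S'$ on $U_{4a}$ is $o(a^{2r-2})$ as $a\to0$.

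Put $a_0=4a$ and $a_{j+1}=a_j-a/(j+1)^2$, so that $a_j>2a$. We construct inductively holomorphic sections $\gamma\colon U_{a_j}\to Z_{\mathrm{reg}}$ of $g^j$ with disjoint images, starting from the inclusion for $j=0$. If $\gamma(U_{a_{j+1}})$ avoids $Y$, then $\gamma|_{U_{a_{j+1}}}$ lifts to $D$ sections of $g^{j+1}$. Otherwise we discard $\gamma$. In that case, Lelong's inequality shows that the hypersurface $\gamma^{-1}(Y)$ of $U_{a_j}$ has mass at least a constant times $(a/(j+1)^2)^{2r-2}$. The sum of these hypersurfaces is at most $g^j_*[Y]$. Give each section of $g^j$ the weight $D^{-j}$. Then the total weight discarded at all steps is at most a constant times $a^{2-2r}$ times the mass of $S'$ on $U_{4a}$.

In the same way, the weight of the sections $\gamma$ of $g^l$ such that $P_k$ has a zero on $\gamma(U_a)$ is at most a constant times $a^{2-2r}$ times the mass of $S_k$ on $U_{2a}$. So we can fix $a$ such that, for all large $k=pl$ in our subsequence, there are at least $\frac34D^l$ sections $\gamma\colon U_a\to Z_{\mathrm{reg}}$ of $f^k$ whose images are disjoint and contain no zero of $P_k$.

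Since $(f^k)^*T=d^kT$, we have $\mu(\gamma(U_{a/4}))=D^{-l}\mu(U_{a/4})$. By the hypothesis on $\int\varphi_k\,d\mu$, at least $\frac12D^l$ of these sections satisfy
$$
\sup_{U_{a/4}}\varphi_k\circ\gamma\geq-\frac{4\kappa k}{\mu(U_{a/4})}.
$$
Call them good. Let $\psi$ be a bounded potential of $T$ on $U_a$. As $P_k$ has degree $d^k$ and no zero on $\gamma(U_a)$, the function $\varphi_k\circ\gamma+\psi$ is pluriharmonic. It is at most $\sup\psi$. Harnack's inequality gives a constant $\kappa'$, independent of $k$, such that $\varphi_k\geq-\kappa'k$ on $\gamma(U_{a/2})$ for every good $\gamma$.

Let $O_k$ be the union of the sets $\gamma(U_{a/4})$ for good $\gamma$, and put $\theta=\mu(U_{a/4})/2$. Let $\eta$ be smaller than the distance from $U_{a/4}$ to $Z\setminus U_{a/2}$. If $\Sigma$ is as in (ii), then it lies in $(g^l)^{-1}(U_{a/2})$. Each $\gamma(U_{a/2})$ is open and closed in this set. Hence $\Sigma\subseteq\gamma(U_{a/2})$ for a good $\gamma$.
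\end{proof}

\section{Proof of the main results}\label{Sec3}

Subsection \ref{sec3.1} is devoted to Proposition \ref{mainprop}. The two theorems and the corollary are deduced in subsection \ref{sec3.2}.

\subsection{Proof of Proposition \ref{mainprop}}\label{sec3.1}

We keep the notation of Section \ref{Sec2}. By Lemma \ref{colength}, we need to show that most forms of degree $d^k$ do not vanish to a very high order. If many did, one of them would have small height. It would then be very small on a level set of $G$, and not too small on most of a lower level set. We will join the two level sets by Brownian paths and contradict Lemma \ref{branches}.

Let $(\beta_s)_{s\geq0}$ be Brownian motion on the compact Riemann surface $\widetilde C(\C)$, started at $b\in B_0$ with probability proportional to $m_b$. For $\tau>0$, let $s(\tau)$ be the first time at which $G(\beta_s)=\tau$, and let $\omega_\tau$ be the law of $\beta_{s(\tau)}$. Thus $\omega_\tau$ is an average of harmonic measures of $\Omega(\tau)$.

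By Lemma \ref{harmonic}, the map $\pi_n$ has local holomorphic lifts $X_n$ to $\C^{N+1}$ on $\Omega(0)$ with $\cG(X_n)=0$. They are unique up to constants of modulus one. So they can be continued along paths, and their Euclidean norm $|X_n|$ is well defined. The set $\{\cG=0\}$ is a compact subset of $\C^{N+1}\setminus\{0\}$. Hence $X_n(\beta_s)$, stopped at any $s(\tau)$, is a martingale bounded independently of $n$. Put
$$
s_{n,j}=s\Bigl(\frac1{jc_n}\Bigr),\qquad E_n(j)=\mathbf E\,|X_n(\beta_{s_{n,j}})|^2.
$$
These numbers are bounded and nondecreasing in $j$. The projection from $\{\cG=0\}$ to $\PP^N(\C)$ is Lipschitz. So Doob's maximal inequality gives a constant $\kappa_1$ such that
\begin{equation}\label{doob}
\mathbf P\bigl(\diam\pi_n(\beta_{[s_{n,j},\,s_{n,j'}]})>\eta\bigr)\leq\kappa_1\eta^{-2}\bigl(E_n(j')-E_n(j)\bigr)
\end{equation}
for all $n$, all $j<j'$ and all $\eta>0$.

We apply Lemma \ref{recur} to this family and obtain $\cN$, $\cK$ and $Z$. We enlarge $K$ so that $Z$ is defined over $K$ and $K\not\subseteq\mathbb R$. Let $Q$ be a form vanishing on $Z$. By Lemma \ref{schwarz}(ii), we have $\lambda_n(Q)/c_n\to+\infty$ along $\cN$. Applying Lemma \ref{schwarz}(i) to generators of the ideal of $Z$, we get the following for every place $v$.
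\begin{equation}\label{close}
\begin{minipage}{0.85\textwidth}
If $\tau_nc_n\to t>0$ along $\cN$, then the closure of $\pi_n(\Omega_v(\tau_n))$ lies in any given neighborhood of $Z_v^{\mathrm{an}}$ for all large $n\in\cN$.
\end{minipage}
\end{equation}

We first identify the limit of the harmonic measures.

\begin{lemma}\label{boundary}
For $t$ in a sequence of positive numbers tending to $0$, let $\sigma_t$ be a weak limit of measures $(\pi_n)_*\omega_{\tau_n}$, where $n\to\infty$ in a subset of $\cN$ and $\tau_nc_n\to t$. Then $\sigma_t\to\mu$. Moreover, every form $P$ over $K$ which does not vanish on $Z$ satisfies
\begin{equation}\label{mahler}
n_{v_0}\int\log\frac{\|P\|}{\sup_{\PP^N}\|P\|}\,d\mu\geq-h(P).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{close}, each $\sigma_t$ is supported on $Z(\C)$. Fix $P$ as in the statement. Since $w_0(P)<+\infty$, Lemma \ref{schwarz}(ii) gives $\lambda_{n,b}(P)=O(c_n)$ for $b\in B_0$ and large $n\in\cN$. Let $\mathcal V\ni v_0$ be a finite set of places outside which $\sup_{\PP^N}\|P\|_v=\sup_Z\|P\|_v=1$.

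We apply Lemma \ref{schwarz}(iii). For $v\notin\mathcal V$ take $\tau_v=0$ and $M_v=0$, and for $v\in\mathcal V$ take $\tau_v=\tau_n$. For $v\in\mathcal V\setminus\{v_0\}$, we can take the constant $M_v=\log\sup_Z\|P\|_v+o(1)$ by \eqref{close}. For $v_0$, take the integral of $\log\|P\|\circ\pi_n$ against harmonic measure. As $\log\|P\|$ is upper semicontinuous, letting $n\to\infty$ gives
$$
n_{v_0}\int\log\|P\|\,d\sigma_t+\sum_{v\neq v_0}n_v\log\sup_Z\|P\|_v\geq-O(t).
$$
So every accumulation point $\sigma$ of the $\sigma_t$ satisfies
\begin{equation}\label{positive}
n_{v_0}\int\log\|P\|\,d\sigma+\sum_{v\neq v_0}n_v\log\sup_Z\|P\|_v\geq0.
\end{equation}

The variety $Z$ is periodic, so its canonical height is zero. We use the following consequence of Yuan's bigness theorem and Minkowski's theorem, which is the main step in the proof of his equidistribution theorem \cite[Section 3]{Yua08}. For every continuous real function $\phi$ on $Z(\C)$ and every $\varepsilon>0$, there are a number $\alpha>0$ and a form $P$ over $K$, not vanishing on $Z$, such that
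$$
n_{v_0}\log\sup_Z\bigl(\|P\|\exp(-\alpha\phi)\bigr)+\sum_{v\neq v_0}n_v\log\sup_Z\|P\|_v\leq-n_{v_0}\alpha\Bigl(\int\phi\,d\mu-\varepsilon\Bigr).
$$
Together with \eqref{positive}, this gives $\int\phi\,d\sigma\geq\int\phi\,d\mu-\varepsilon$. Since $\phi$ and $\varepsilon$ are arbitrary, $\sigma=\mu$. Now \eqref{mahler} follows from \eqref{positive}.
\end{proof}

Next we construct forms of degree $d^k$ and height $O(k)$. The components of $F$ have no nontrivial common zero. So for some $d_0$, the monomials of degree at most $d_0$ generate $K[u,z_1,\dots,z_N]$ as a module over $K[u^d,F_1,\dots,F_N]$. By induction, the forms of degree $d^k$ are spanned by products
$$
Q=H_0\cdot(H_1\circ F)\cdots(H_k\circ F^k),
$$
where the $H_i$ are monomials of degree at most $\max\{d_0,1\}$. For $k\geq1$ such a product satisfies $\log\sup\|Q\|_v\leq kA_v$, where the constants $A_v\geq0$ depend only on $F$ and vanish for almost all $v$.

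Choose products $Q_1,\dots,Q_J$ which form a basis of the forms of degree $d^k$ modulo the ideal of $Z$, and let $V_k$ be their span over $K$. Then $d^{kr}/r!\leq J\leq(d^k+1)^N$. Put
$$
W_{k,n}=\{P\in V_k\mid\lambda_n(P)\geq k^2c_{n+k}\}.
$$

\begin{lemma}\label{siegel}
If $\dim W_{k,n}\geq\frac12\dim V_k$, then $W_{k,n}$ contains a nonzero form $P=\sum x_iQ_i$ such that both $h(P)$ and the Weil height of $[x_1,\dots,x_J]$ are at most $\kappa_2k$. Here $\kappa_2$ is independent of $k$ and $n$.
\end{lemma}

\begin{proof}
Identify $V_k$ with $K^J$, with the Euclidean norm at infinite places and the maximum norm at finite places. Write $\mathrm{ht}(W)$ for the logarithmic height of a subspace $W$ with respect to these norms. For a nonzero linear functional $\ell$ on $W$ with operator norms $|\ell|_v$, we have $\mathrm{ht}(\ker\ell)=\mathrm{ht}(W)+\sum_vn_v\log|\ell|_v$.

Let $W$ be a subspace with $W_{k,n}\subsetneq W\subseteq V_k$. Let $\lambda<k^2c_{n+k}$ be the minimum of $\lambda_n$ on $W$, and choose $P_0\in W$ and $b\in B_0$ with $\lambda_{n,b}(P_0)=\lambda$. Define $\ell(P)=(\pi_n^*P/\pi_n^*P_0)(b)$ for $P\in W$. Then $\ell\neq0$ and $W_{k,n}\subseteq\ker\ell$. For $P\in W\otimes K_v$, Lemma \ref{schwarz}(i) gives
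$$
\log|\ell(P)|_v+\Phi_v(P_0,n,b)\leq\log\sup_{\PP^N}\|P\|_v.
$$
By \eqref{product}, we get $\sum_vn_v\log|\ell|_v\leq k\sum_vn_vA_v+\frac12\log J=O(k)$.

Starting from $V_k$, which has height $0$, we reach $W_{k,n}$ in at most $J/2$ such steps. So $\mathrm{ht}(W_{k,n})\leq O(k)\dim W_{k,n}$. By Siegel's lemma \cite{BV83}, a nonzero subspace $W\subseteq K^J$ contains a nonzero vector of Weil height at most $\mathrm{ht}(W)/\dim W$ plus a constant depending only on $K$. This gives the bound on $[x_1,\dots,x_J]$, and the bound on $h(P)$ follows from that on the $Q_i$.
\end{proof}

The following is our substitute for B\'ezout's theorem.

\begin{proposition}\label{bezout}
For every large $k\in\cK$, we have $\dim W_{k,n}<\frac12\dim V_k$ for all large $n\in\cN$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{siegel} and Northcott's theorem, for infinitely many $k\in\cK$ there are a nonzero $P_k\in V_k$ and an infinite set $\cN_k\subseteq\cN$ such that
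$$
h(P_k)\leq\kappa_2k\qquad\text{and}\qquad\lambda_n(P_k)\geq k^2c_{n+k}\quad(n\in\cN_k).
$$
By \eqref{mahler}, Lemma \ref{branches} applies to these forms. Let $\varphi_k$, $\eta$, $\theta$, $\kappa'$ and $O_k$ be as in that lemma. By Lemma \ref{recur}(iii), we can fix $j$ such that
\begin{equation}\label{quiet}
\kappa_1\eta^{-2}\bigl(\mathcal E_k(j')-\mathcal E_k(j)\bigr)\leq\theta/2\qquad\text{for all }j'>j\text{ and }k\in\cK.
\end{equation}
Then we fix $k>j\kappa'$ for which $O_k$ exists.

For $n\in\cN_k$ and $j'>j$, consider the image under $\pi_n$ of the Brownian path between the times $s_{n+k,j}$ and $s_{n+k,j'}$. It is a random compact connected set $\Sigma\subseteq\PP^N(\C)$, with an initial point $x$ and a final point $x'$. At the initial time we have $G=1/(jc_{n+k})$. So Lemma \ref{schwarz}(i) gives $\varphi_k(x)\leq-k^2/j$.

With the Hausdorff metric, the triples $(\Sigma,x,x')$ with $\Sigma$ compact connected and $x,x'\in\Sigma$ form a compact metric space. Take a weak limit of the laws of our triples along a subsequence of $\cN_k$, and then a weak limit along a sequence $j'\to\infty$. The resulting random triple has the following properties.
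\begin{enumerate}
\item Almost surely $\Sigma\subseteq Z(\C)$, by \eqref{close}.
\item Almost surely $\varphi_k(x)\leq-k^2/j$, since $\|P_k\|$ is continuous.
\item The point $x'$ has law $\mu$, by Lemma \ref{boundary} with $t=1/(j'\rho_k)$.
\item We have $\diam f^k(\Sigma)>\eta$ with probability at most $\theta/2$. Indeed, this is an open condition and $f^k\circ\pi_n=\pi_{n+k}$, so we can use \eqref{doob} with $n+k$ in place of $n$, and then \eqref{quiet}.
\end{enumerate}
With probability at least $\theta/2$, we thus have $x'\in O_k$ and $\diam f^k(\Sigma)\leq\eta$. Lemma \ref{branches} then gives $\varphi_k(x)\geq-\kappa'k$. This contradicts (ii), since $k>j\kappa'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
If the sequence $(c_n)$ were bounded, then $W_{k,n}$ would be defined in $V_k$ by $O(k^2)$ linear conditions. This contradicts Proposition \ref{bezout}. Since $(c_n)$ is nondecreasing, it tends to infinity. By Lemma \ref{schwarz}(ii), we get
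$$
\lim_{n\in\cN}\frac{\lambda_n(P)}{c_{n+k}}=\frac{w_0(P)}{\rho_k}
$$
for every form $P$ over $\Qb$. Apply this to a basis of $\{P\in V_k\otimes\Qb\mid w_0(P)>k^2\rho_k\}$. We see that this space is contained in $W_{k,n}\otimes\Qb$ for large $n\in\cN$. By Proposition \ref{bezout},
$$
L(k^2\rho_k)\geq\frac12\dim V_k\geq\frac{d^{kr}}{2\cdot r!}
$$
for all large $k\in\cK$. Lemma \ref{colength} completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec3.2}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that no such $\varepsilon$ exists. By Lemma \ref{harmonic}, the given point at infinity is preperiodic. Replace $C$ by a forward image and $f$ by an iterate. Then $\overline C$ contains a fixed point $q\in H_\infty$ which is not exceptional. By Proposition \ref{mainprop}, the curve $C$ is preperiodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
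By Lemma \ref{special}(i) below, the points of $\overline C\cap H_\infty$ are preperiodic. After the same replacements, we may assume that $\overline C$ contains a fixed point $q\in H_\infty$ with $e=e_{f_\infty}(q)<d$. We use subsection \ref{sec2.1} over the algebraic closure $\Bbbk$ of a finitely generated field of definition.

We claim that $c_n\geq d^n/e$ for all $n$. Suppose that $ec_{n_0}<d^{n_0}$. A general algebraic specialization $(f_t,\pi_t)$, as in the Appendix, has the same numbers $e$ and $c_{n_0}$. Write $c_n(t)$ for the sequence attached to $\pi_t$. By \eqref{triangle} and induction, we have $ec_n(t)<d^n$ and $c_{n+1}(t)\leq ec_n(t)$ for all $n\geq n_0$. So $c_n(t)/d^n\to0$.

On the other hand, the specialized curve $C_t$ is preperiodic by Lemma \ref{special}(ii), Lemma \ref{excmult} and Theorem \ref{thmA}. The positive number $c_n(t)/d^n$ is the ratio of the orders of $\fm$ and $u$ along a branch at infinity of $f_t^n(C_t)$. So it takes only finitely many values. This contradiction proves the claim.

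Apply Lemma \ref{recur} with $E_n(j)=0$. The claim gives $\rho_k\geq d^k/e$. Together with \eqref{bez}, it also gives $w_0(P)\leq ed^k\deg\overline C$ for every form $P$ of degree $d^k$ which does not vanish on $Z$. For large $k$, no such form satisfies $w_0(P)>k^2\rho_k$, and hence $L(k^2\rho_k)\geq d^{kr}/r!$. The point $q$ is not exceptional by Lemma \ref{excmult}. So $C$ is preperiodic by Lemma \ref{colength}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $k$ with $d^k>2^{N-1}(N-1)!$. Consider the regular endomorphisms of degree $d$ such that $e_{f_\infty^k}(x)<d^k$ for all $x\in H_\infty$. They form a Zariski open set, because multiplicity is upper semicontinuous and $H_\infty$ is proper. For such a map, every cycle at infinity has mean multiplicity less than $d$, so Theorem \ref{thmB} applies to every curve.

The parameter space is irreducible, so it remains to give one example. Multiplication by $\sqrt{-d}$ on $\C/\mathbb Z[\sqrt{-d}]$ induces a map of degree $d$ on the quotient $\PP^1$ by $\pm1$, and all its iterates have local degrees at most $2$. Its $(N-1)$-st symmetric power is an endomorphism of $\PP^{N-1}$ given by forms of degree $d$, and all its iterates have local degrees at most $2^{N-1}(N-1)!$. These forms define a regular endomorphism of $\A^N$ in our open set.
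\end{proof}

\section{Appendix: specialization}

Let $f$ and $C$ be defined over $\C$, and use Notation \ref{nota}. The maps $f$ and $\pi$ and the points of $B$ are defined over a finite extension $K'$ of a purely transcendental field $\Q(\mathbf T)$, where $\mathbf T=(T_1,\dots,T_s)$. We spread them out over a variety $S$ with function field $K'$ which is finite \'etale over an open subset of $\A^s_{\Q}$. After shrinking this open subset, the maps $f_t$ are regular of degree $d$, and the curves $\widetilde C_t$ form a smooth projective family with geometrically connected fibers. We may also assume that the points of $B$ give disjoint sections and that $\pi^*H_\infty=\sum m_b[b]$ over $S$. Put $C_t=\pi_t(\widetilde C_t)\cap\A^N$.

\begin{lemma}\label{special}
Suppose that $C$ contains infinitely many preperiodic points.
\begin{enumerate}
\item The points of $\overline C\cap H_\infty$ are preperiodic.
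\item For every $t\in S(\Qb)$, the curve $C_t$ contains a sequence of distinct algebraic points whose canonical heights for $f_t$ tend to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Moriwaki's height over $\overline{\Q(\mathbf T)}$ attached to $(\PP^1_{\mathbb Z})^s$ \cite[Sections 3--4]{Mor00}. It is defined by a family of absolute values satisfying the product formula. It has the Northcott property, and it is bounded on the preperiodic points of $f$. The height of a tuple of coprime polynomials in $\mathbb Z[\mathbf T]$ bounds, up to a constant factor, their degrees and the logarithms of their coefficients. Fix $t$, with image $t_0\in\A^s(\Qb)$. The implied constants below do not depend on $n$.

For each $n$, choose a linear form $\ell$ in the affine coordinates $x_1,\dots,x_N$ which vanishes neither at the points $\pi_n(b)\in H_\infty$ nor at their specializations above $t_0$. The number of these points is bounded, so we can take $\ell$ with bounded integer coefficients. Fix $i$ and put $x=\ell\circ\pi_n$ and $y=x_i\circ\pi_n$. The function $x$ has degree $\delta=d^n\deg\overline C$. Near the points of $S$ above $t_0$, it defines a finite flat map from the family of curves to $\PP^1$. Let $\Psi(X,Y)\in K'[X,Y]$ be the characteristic polynomial of $y$ over $K'[x]$. It is monic in $Y$, has total degree $\delta$, and its coefficients are regular above $t_0$. Its part of degree $\delta$ is
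\begin{equation}\label{top}
\prod_{b\in B}\Bigl(Y-\frac{x_i}{\ell}(\pi_n(b))\,X\Bigr)^{d^nm_b}.
\end{equation}

We claim that $\Psi$ has height $O(\delta)$. It is a power of an absolutely irreducible polynomial $\Psi_0$, say of degree $\delta_0$. The curve $\Psi_0=0$ contains the images of infinitely many preperiodic points, which have height $O(1)$. So the space $\Psi_0\cdot K'[X,Y]_{\leq\delta_0}$ is defined inside $K'[X,Y]_{\leq2\delta_0}$ by $O(\delta_0^2)$ linear equations of height $O(\delta_0)$, namely evaluations at such points. Hence its height is $O(\delta_0^3)$. By the lemmas of Gauss and Gelfond on products of polynomials, its height is also at least $\binom{\delta_0+2}{2}(\mathrm{ht}(\Psi_0)-O(\delta_0))$. So $\mathrm{ht}(\Psi_0)=O(\delta_0)$, and the claim follows.

Applying the same lemmas to \eqref{top}, we see that the points $\pi_n(b)\in\PP^N(K')$ have bounded height. The Northcott property gives (i).

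Let $\Psi^*\in\mathbb Z[\mathbf T][X,Y]$ be the primitive multiple of the norm of $\Psi$ from $K'$ to $\Q(\mathbf T)$. Its degrees and the logarithms of its coefficients are $O(\delta)$. The norm is monic in $Y$ and regular at $t_0$, so $\Psi^*(t_0)\neq0$. Thus $\Psi^*(t_0)$ has Weil height $O(\delta)$, and so does its factor $\Psi_t$.

Let $\zeta$ be a root of unity. The roots of $\Psi_t(\zeta,Y)$ are the values of $y$ at the $\delta$ points of $\widetilde C_t$ where $x=\zeta$, counted with multiplicity. Their average height is $O(1)$. This holds for every $i$, so one of these points has an image of height $O(1)$ under $f_t^n\circ\pi_t$. As $\zeta$ varies, we obtain infinitely many points of $C_t$ of canonical height $O(d^{-n})$. Letting $n\to\infty$ proves (ii).
\end{proof}

\end{document}
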